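\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\bk}{{\boldsymbol k}}
\newcommand{\bl}{{\boldsymbol l}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\Ito}{\text{\rm It\^o}}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
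\newcommand{\one}{\mathbf 1_+}

\title{A transfer principle for geometric stochastic PDEs of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution theory for SPDEs driven by space-time white noise satisfies the \emph{chain rule} if it commutes with smooth changes of the unknown, and the \emph{It\^o isometry} if its laws depend on the noise coefficient $\sigma$ only through $\sigma\sigma^\top$. Bruned, Gabriel, Hairer and Zambotti showed that both can hold for heat equations on the circle. We prove that both can hold for semilinear systems with principal part $-(-\Delta)^{N/2}$ on the $d$-dimensional torus, for every even $N$ and every $d<N$, which is the whole range in which solutions are functions. We also classify the solution theories with the two properties. The main tool is a transfer principle, modelled on Ferrucci's for branched rough paths, which projects arbitrary counterterms onto geometric ones by means of a connection carried by the equation. As a consequence we construct, up to explosion, an intrinsic stochastic polyharmonic map heat flow into any closed Riemannian manifold, including the biharmonic flow in dimensions two and three.
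\end{abstract}

\section*{Introduction}

The two classical interpretations of a stochastic differential equation $\mathrm dY=\sigma_i(Y)\,\mathrm dW^i$ each have a symmetry that the other lacks. Stratonovich solutions obey the chain rule. The law of an It\^o solution depends on the vector fields $\sigma_i$ only through $g=\sigma_i\otimes\sigma_i$. Meyer \cite{Mey81} and \'Emery \cite{E90} observed that the conflict disappears once a connection is given, since the Christoffel symbols turn It\^o differentials into vectors. Ferrucci \cite{Fer25} extended this \emph{transfer principle} to branched rough paths of any regularity. His idea is to rewrite partial derivatives of all orders in terms of symmetrised covariant ones, so that the higher derivatives of a change of coordinates cancel. Cont \cite{Con26} has recently developed a related principle for paths with finite $p$-th variation.

The same two symmetries can be required of a singular SPDE. We consider systems
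\begin{equation}\label{eq:spde}
\partial_tu=-(-\Delta)^{N/2}u+F(u)+\sigma_i(u)\xi_i,\qquad u\colon\R_+\times\T^d\to\R^n,
\end{equation}
where $N$ is even, the $\xi_i$ are independent space-time white noises, and $F(u)$ is a differential polynomial with at most $N$ derivatives in each term. This class is closed under changes of the unknown, and contains the Langevin equations of the polyharmonic energies of maps into a Riemannian manifold. For $d<N$, the theory of regularity structures \cite{Hai14,BHZ19,CH16,BCCH21} provides a finite-dimensional family of notions of solution, which differ by finite counterterms. It does not say whether any of them is intrinsic. For $d\geq N$ even the linear equation has no function-valued solution.

For $N=2$ and $d=1$, Bruned, Gabriel, Hairer and Zambotti \cite{BGHZ22} proved that some members of the family have both symmetries. They obtain each symmetry from a suitable regularisation, and reconcile the two by a dimension count in a $54$-dimensional space of trees with at most four noises. Later work, surveyed in \cite{Bru26}, has remained with second-order equations in one space dimension. Bruned and Dotsenko \cite{BD24} describe the counterterms compatible with the chain rule for any number of noises, using operads and homological algebra. Bellingeri and Bruned \cite{BB24} treat a scalar unknown, in which case they also obtain the It\^o isometry. To our knowledge it has remained open whether the two symmetries are compatible for systems beyond the case of \cite{BGHZ22}. Explicit counting cannot decide this, because the divergent trees of \eqref{eq:spde} contain up to $2\lfloor N/(N-d)\rfloor$ noises, which is $2N$ when $d=N-1$. Moreover, the counterterms contain up to $d$ derivatives of $u$ and modify coefficients on which other counterterms depend, so that renormalisations no longer simply add.

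Here we settle the question for all even $N$ and all $d<N$. Our two main results are Theorem \ref{thm:main}, which constructs and classifies the solution theories with both symmetries, and Theorem \ref{thm:mfd}, which defines the corresponding solutions on manifolds. The key step, Theorem \ref{thm:transfer}, is a transfer principle for counterterms. Every equation of the form \eqref{eq:spde} carries a connection. Evaluating a counterterm in the normal coordinates of this connection makes it geometric, and since the connection does not involve $\sigma$, doing so respects the It\^o isometry. This replaces the dimension count at every order. The use of normal coordinates to obtain covariant counterterms is familiar in the physics of sigma models \cite{Fri85}. From \cite{BGHZ22} we take the two regularisations of Section \ref{sec:approx} and the small-noise argument of Proposition \ref{prop:one}, which we adapt to the present nonlinear setting.

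Section \ref{sec:back} fixes the setting and states the results that we import. Section \ref{sec:counter} introduces the group of counterterms, and Section \ref{sec:transfer} proves the transfer principle. In Section \ref{sec:approx} we show that two regularisations, one for each symmetry, converge after renormalisation. The symmetries are combined in Section \ref{sec:both} and applied to manifold-valued equations in Section \ref{sec:mfd}. We close in Section \ref{sec:concl} with some questions that remain.

\section{Background on subcritical SPDEs of order $N$}\label{sec:back}

\subsection{Equations and their symmetries}
Throughout, $N$ is even, $1\leq d<N$, and
\[
L\coloneq-(-\Delta)^{N/2},\qquad \alpha\coloneq\tfrac12(N-d)\geq\tfrac12 .
\]
We fix $\eta\in(0,\frac12)$ and independent white noises $\xi_1,\xi_2,\ldots$ on $\R\times\T^d$. Repeated indices $i$ are summed, and $\one$ is the indicator of positive times.

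\begin{defn}[Equations]
A \emph{drift} on an open set $V\subseteq\R^n$ is an expression
\[
F(u)=\sum_{\bk}F_\bk(u)[\partial^{k_1}u,\ldots,\partial^{k_r}u].
\]
Here $\bk=(k_1,\ldots,k_r)$, $r\geq0$, ranges over multisets of spatial multi-indices with $1\leq|k_j|\leq N-1$ and \emph{weight} $|\bk|\coloneq\sum_j|k_j|\leq N$. Each $F_\bk$ is a smooth function on $V$ with values in the $r$-linear maps to $\R^n$, symmetric in slots with equal multi-indices. An \emph{equation} is a pair $E=(F,\sigma)$ of a drift and smooth vector fields $\sigma_1,\ldots,\sigma_m$ on $V$, with $m$ arbitrary. We write $\sigma\sim\bar\sigma$ if $\sigma_i\otimes\sigma_i=\bar\sigma_i\otimes\bar\sigma_i$, where the number of fields may differ.
\end{defn}

For fixed $n$ and $m$, equations carry the topology of locally uniform convergence of all derivatives of the coefficients. A smooth map $\varphi\colon V\to V'\subseteq\R^{n'}$ \emph{relates} $E$ to $E'$ if, for all germs of smooth maps $u$ into $V$,
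\begin{equation}\label{eq:related}
D\varphi(u)\big(Lu+F(u)\big)=L\varphi(u)+F'(\varphi(u)),\qquad D\varphi\,\sigma_i=\sigma_i'\circ\varphi .
\end{equation}
If $\varphi$ is a diffeomorphism, the derivatives of order $N$ cancel and \eqref{eq:related} defines an equation $E'=\varphi_*E$. We write $\varphi^*=(\varphi^{-1})_*$. The chain rule preserves weights, so the part of $\varphi_*F$ of weight $w$ is an affine function of the part of $F$ of weight $w$. We have $\varphi_*(F+H)=\varphi_*F+\varphi_\sharp H$, where $(\varphi_\sharp H)(\varphi(u))\coloneq D\varphi(u)H(u)$.

Let $C^\eta$ be the closure of the smooth maps $\T^d\to\R^n$ in the $\eta$-H\"older norm. A \emph{path} is a continuous map $u\colon[0,T_*)\to C^\eta$ which is unbounded if $T_*<\infty$. We write $u_j\to u$ if, for each $T<T_*(u)$, the $u_j$ are eventually defined on $[0,T]$ and converge there uniformly. This convergence comes from a separable metric, obtained by cutting paths off when their running norm exceeds $R$ and summing over $R\in\mathbb N$.

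\begin{defn}[The two symmetries]
Suppose that a random path $S(E;u_0)$ is given for each equation $E$ on each $\R^n$ and each initial condition $u_0$. We consider the following properties.
\begin{description}
\item[Chain rule.] If $\varphi\colon\R^n\to\R^{n'}$ is smooth and relates $E$ to $E'$, then almost surely $S(E';\varphi(u_0))=\varphi(S(E;u_0))$ up to the explosion time of $S(E;u_0)$.
\item[It\^o isometry.] If $\sigma\sim\bar\sigma$, then $S(F,\sigma;u_0)$ and $S(F,\bar\sigma;u_0)$ have the same law.
\end{description}
\end{defn}

Both properties pass to limits in probability. For the first, note that a limit of paths which are uniformly bounded on $[0,T]$ cannot explode on $[0,T]$.

We use the classical theory of $\partial_tu=Lu+F(u)+f$, with $f$ smooth and possibly of the form $\sigma_i(u)f_i$. For smooth $u_0$ there is a unique maximal solution. It is smooth until its $C^\eta$ norm explodes, and depends continuously on $F$ and $f$ in the smooth topology before that time. Since $\partial_tu(0)=Lu_0+F(u_0)$ when $f=0$, \emph{a drift is determined by its deterministic solutions}.

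\subsection{Trees, models and renormalised equations}
We use the scaling $(N,1,\ldots,1)$ for distances and for orders of space-time derivatives. Fix $\rho\in C_c^\infty$ of integral $1$, supported in $\{\frac12\leq t\leq1,\ |x|\leq1\}$. Let $\rho_\eps$ be its rescaling and $\xi^\delta\coloneq\rho_\delta*\xi$.

The trees associated with \eqref{eq:spde} by \cite{BHZ19} are as follows. Each vertex $\nu$ has a polynomial decoration $\mathfrak n_\nu\in\mathbb N^{1+d}$. It is either a \emph{noise vertex}, with a label $i\leq m$, or a \emph{drift vertex}. Each edge carries a kernel and a spatial derivative of order at most $N-1$. The edges from a noise vertex to its children carry no derivatives, and those from a drift vertex carry derivatives of total order $o_\nu\leq N$. Since the kernels will annihilate polynomials, we discard trees with a leaf that is a drift vertex, other than the polynomials themselves.

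Give the noises degree $\alpha-N-\kappa$ and the kernels degree $N-\kappa$, with $\kappa>0$ small. At $\kappa=0$, a tree with $j$ noises has degree
\begin{equation}\label{eq:degree}
|\tau|_0=j\alpha-N+\sum_{\nu\text{ drift}}(N-o_\nu)+\sum_\nu|\mathfrak n_\nu| .
\end{equation}
If $u$ is assigned regularity $\eta$, each term of $F(u)+\sigma_i(u)\xi_i$ has regularity above $\eta-N$, so the rule is subcritical. We may thus fix $\kappa$ so small that the non-polynomial trees of negative degree are those with $|\tau|_0\leq0$, and that no degree lies in $[N+\frac18,N+\frac14]$. Three facts follow from \eqref{eq:degree}.
\begin{itemize}
\item A subtree that omits the noise of one of its vertices is not of negative degree, since that vertex counts as a drift vertex with $o_\nu=0$.
\item Contracting a negative subtree with $j\geq1$ noises gives a drift vertex with $o_\nu\leq N-j\alpha<N$, the derivatives created by the contraction included. Hence the rule is complete.
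\item A tree other than a single undecorated noise has $|\tau|_0\geq-\frac12(N+d)+\frac12$. Indeed, either $j\geq2$, or the sums in \eqref{eq:degree} contribute at least $1$. This gives the power-counting hypotheses of \cite{CH16,HS24}.
\end{itemize}

Suppose the root of $\tau$ has decoration $\mathfrak n$ and is joined to $\tau_1,\ldots,\tau_r$ by edges with derivatives $k_1,\ldots,k_r$. Its elementary differential is
\[
\Upsilon[\tau]\coloneq(\partial^{\mathfrak n}D_{k_1}\cdots D_{k_r}f)\big[\Upsilon[\tau_1],\ldots,\Upsilon[\tau_r]\big],
\]
where $f$ is $\sigma_i$ or $F$ according to the type of the root, and $D_k$ differentiates in the variable $\partial^ku$. If there are several unknowns, each with its own kernel, the kernel on an edge specifies both the unknown in $D_{k_j}$ and the right hand side used in $\Upsilon[\tau_j]$.

We consider non-anticipative kernels $K+R$. Here $R$ is smooth and rapidly decaying in space, while $K$ is supported in the unit ball, annihilates polynomials of sufficiently high degree, and satisfies
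\begin{equation}\label{eq:kernel}
|\partial^kK(z)|\lesssim_k|z|^{-d-\kappa-|k|}.
\end{equation}
The Green's function $P$ of $\partial_t-L$ is of this form, even with $\kappa=0$ and with $K$ supported in the ball of radius $\frac12$ \cite[Lemmas 5.5 and 7.7]{Hai14}. The following theorem collects what we import.

\begin{thm}[{\cite{Hai14,BHZ19,CH16,HS24,BCCH21}}]\label{thm:box}
Fix finitely many such kernels, and let $Z^\delta$ be the BPHZ model over $\xi^\delta$.
\begin{enumerate}
\item \emph{\cite[\S6.3]{BHZ19}.} The renormalisation constants of the negative trees are given recursively by
\begin{equation}\label{eq:bphz}
\ell(\tau)=-\sum_A\ell(A)\,\mathbb E\big[\boldsymbol\Pi(\tau/A)(0)\big].
\end{equation}
Here $\boldsymbol\Pi$ is the canonical lift, $\ell$ is multiplicative, and $A\otimes\tau/A$ ranges over the terms of the extraction-contraction coproduct other than $A=\tau$. Thus $A$ is a possibly empty forest of disjoint negative subtrees. The coefficients and decorations in this sum do not depend on the kernels.
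\item \emph{\cite[Theorems 2.15 and 2.31]{CH16}; see also \cite{HS24}.} The models $Z^\delta$ converge in probability. The moments of their norms are bounded uniformly in $\delta$, in terms of finitely many of the constants in \eqref{eq:kernel}.
\item \emph{\cite[\S\S6--7]{Hai14}.} Let $\gamma=N+\frac18$, and let $\cD_t^{\gamma,\eta}$ be the space of function-like singular modelled distributions on $(0,t]\times\T^d$. Reconstruction is bounded from $\cD^{\gamma,\eta}_t$ to $L^\infty([0,t],C^\eta)$. There is $c\in(0,\frac18)$ such that, if $\mathcal P$ is the lift of any of the kernels, the maps
\[
U\mapsto\mathcal P\one F(U),\qquad U\mapsto\mathcal P\one\sigma_i(U)\Xi_i
\]
are bounded and Lipschitz from balls of $\cD_t^{\gamma,\eta}$ to $\cD_t^{\gamma+c,\eta+c}$, for $t\leq T$. As maps into $\cD_t^{\gamma,\eta}$, their Lipschitz constants are $O(t^{c/N})$. All constants depend only on $T$, on the ball, and on norms of the model, kernels and coefficients. For the kernel $P$, the problem
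\begin{equation}\label{eq:fix}
U=Pu_0+\mathcal P\one\big(F(U)+\sigma_i(U)\Xi_i\big)
\end{equation}
has a unique maximal solution, continuous in the model, in $E$ and in $u_0\in C^\eta$.
\item \emph{\cite[\S\S3 and 5]{BCCH21}.} For the model $Z^\delta$, the reconstruction of a solution to a system of such fixed point problems solves the corresponding integral equations driven by $\xi^\delta$, with
\begin{equation}\label{eq:counter}
\sum_{\tau\text{ negative}}\frac{\ell(\tau)}{\varsigma(\tau)}\Upsilon[\tau]
\end{equation}
added to each right hand side. Here $\varsigma(\tau)$ is the symmetry factor.
\end{enumerate}
\end{thm}

The exponents in item 3 are checked as follows. A monomial with $r\geq1$ derivative factors lies in $\cD^{\gamma-|\bk|+(r-1)\eta,\,r\eta-|\bk|}$, and $r\geq2$ if $|\bk|=N$. Hence all terms, including $\sigma_i(U)\Xi_i$, lie in $\cD^{\gamma-N+\eta,\,2\eta-N}$ and take values in sectors of regularity above $\eta-N$.

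We write $S(E;u_0)$ for the reconstruction of the solution of \eqref{eq:fix} for the limiting model. It is continuous in probability in $(E,u_0)$, and $S(F,0;u_0)$ is the deterministic solution.

\section{The group of counterterms}\label{sec:counter}

We need a class of counterterms that contains \eqref{eq:counter} and is stable under both composition and transfer. It is convenient to define it without trees. Assign a \emph{dimension} to the jets of an equation by
\[
\dim D^aF_\bl\coloneq N-|\bl|,\qquad \dim G_{a,b}\coloneq N-d,\qquad\text{where }G_{a,b}\coloneq D^a\sigma_i\otimes D^b\sigma_i .
\]
Dimensions add under products.

\begin{defn}[Counterterms]\label{def:counter}
A \emph{counterterm} $C$ assigns a drift $C(E)$ to every equation $E$ on every open subset of every $\R^n$, subject to two conditions.
\begin{description}
\item[Locality.] Each component of $C(E)_\bk(y)$ is a polynomial in the components of the $D^aF_\bl(y)$ and $G_{a,b}(y)$, not depending on $m$ or on the open set. Each monomial contains at least one factor $G$ and has dimension at most $N-|\bk|$.
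\item[Affine naturality.] Whenever an affine map $\varphi$ relates $E$ to $E'$,
\begin{equation}\label{eq:natural}
D\varphi(u)\,C(E)(u)=C(E')(\varphi(u)).
\end{equation}
\end{description}
We call $C$ \emph{geometric} if \eqref{eq:natural} holds for all smooth $\varphi$ relating $E$ to $E'$. We call it \emph{It\^o} if $C(F,\sigma)=C(F,\bar\sigma)$ whenever $\sigma\sim\bar\sigma$. The three vector spaces are denoted $\cC$, $\cC_\geo$ and $\cC_\Ito$.
\end{defn}

The \emph{degree} of a monomial is its number of factors $G$, which lies between $1$ and $N/(N-d)$. We have
\[
C(F,\sqrt\theta\sigma)=\sum_l\theta^lC^{(l)}(F,\sigma),
\]
where $C^{(l)}$ is the part of degree $l$, so all three spaces are graded. The bound on dimensions implies \emph{triangularity}: $C(E)_\bk$ involves only coefficients $F_\bl$ with $|\bl|>|\bk|$.

A counterterm acts on equations by $\sfc(F,\sigma)\coloneq(F+C(F,\sigma),\sigma)$, which we abbreviate to $\sfc=\id+C$. We write $\sfc_\sigma$ for the map $F\mapsto F+C(F,\sigma)$.

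\begin{lem}\label{lem:group}
The space $\cC$ is finite-dimensional. The set $\cG\coloneq\id+\cC$ is a group under composition, with subgroups $\cG_\geo\coloneq\id+\cC_\geo$ and $\cG_\Ito\coloneq\id+\cC_\Ito$. The part of degree $l$ of $(\id+C)(\id+C')$ is $C^{(l)}+C'^{(l)}$ plus a function of the parts of lower degree.
\end{lem}

\begin{proof}
As $E$ and $m$ vary, the jets fill a set with non-empty interior in the space of tensors with the obvious symmetries. The polynomials in Definition \ref{def:counter} are therefore unique. Apply affine naturality to a dilation of $\R^n$. The variable $D^aF_\bl$ scales with exponent $1-r-a$, where $r$ is the length of $\bl$, and $G_{a,b}$ with exponent $2-a-b$. Each monomial of $C(E)_\bk$ must have the exponent of $F_\bk$, which is at least $1-N$. It has at most $N$ factors of positive dimension, each of exponent at most $2$. Its factors of dimension zero have $r\geq2$, hence exponent at most $-1-a$. So the number of factors and the orders of the derivatives are bounded in terms of $N$.

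A monomial, together with its input and output indices, thus involves at most $n_0=n_0(N)$ coordinates. Extend an equation on the span of these coordinates to $\R^n$, with zero components in the other directions and no dependence on them. Naturality under the inclusion shows that the coefficient of the monomial is determined by the values of $C$ on $\R^{n_0}$. Hence $\dim\cC<\infty$.

The composition of $\id+C$ and $\id+C'$ is $\id+C'+C\circ(\id+C')$. In the last term, $D^aF_\bl$ is replaced by $D^aF_\bl+D^aC'(E)_\bl$. The added monomials have positive degree and dimension at most $N-|\bl|$. This proves locality and the statement on degrees. Each of the two naturality conditions, and the It\^o condition, is clearly stable under composition. Finally, composing $\id+C$ with the identity minus the lowest part of $C$ raises the lowest degree. Finitely many such steps produce an inverse, within the same subgroup.
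\end{proof}

\begin{lem}\label{lem:trees}
The expression \eqref{eq:counter} is a counterterm. The same holds if \eqref{eq:bphz} is evaluated with a kernel on each edge that is chosen independently of the noise labels.
\end{lem}

\begin{proof}
By \eqref{eq:bphz} and Wick's formula, $\ell(\tau)$ is a sum over pairings of the noise vertices. Each term is a product of Kronecker deltas of the paired labels, times a constant that depends neither on the labels nor on $m$. Summing over labels therefore expresses \eqref{eq:counter} through the $G_{a,b}$, at least one of which occurs in each term.

Consider a monomial of $\Upsilon[\tau]$ in which the drift vertex $\nu$ uses the coefficient $F_{\bl_\nu}$. Its dimension is $j\alpha+\sum_\nu(N-|\bl_\nu|)$, and its weight is $\sum_\nu(|\bl_\nu|-o_\nu)+\sum_\nu|\mathfrak n_\nu|$. By \eqref{eq:degree} the two add up to $|\tau|_0+N\leq N$. In particular the weight is below $N$, so no time derivative of $u$ occurs. Affine naturality of $\Upsilon[\tau]$ follows from the chain rule, by induction on $\tau$.
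\end{proof}

\begin{defn}[Solution theories]
A \emph{solution theory} is a family of the form $S\circ\sfc\colon(E;u_0)\mapsto S(\sfc E;u_0)$, with $\sfc\in\cG$.
\end{defn}

Every solution theory is continuous in probability, and agrees with the deterministic solution when $\sigma=0$. In particular, it suffices to check either symmetry for smooth initial conditions.

\section{The transfer of a counterterm}\label{sec:transfer}

A transfer principle needs a connection. We do not have to add one to the data, since one can be read off from the drift. Let $B(y)[a,b]$ be the coefficient in $F$ of the monomial with $\partial_1^{N-1}u=a$ and $\partial_1u=b$, and set
\[
\Gamma[a,b]\coloneq\frac{B[a,b]+B[b,a]}{2c_N},\qquad c_2\coloneq1,\qquad c_N\coloneq(-1)^{N/2+1}N\quad\text{for }N\geq4 .
\]
We regard $\Gamma$ as the Christoffel symbols of a torsion-free connection, with exponential map $\exp_y$. Its jets have dimension zero, and it does not depend on $\sigma$.

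\begin{lem}\label{lem:connection}
If $\varphi$ relates $E$ to $E'$, then $\varphi\circ\exp_y=\exp'_{\varphi(y)}\circ D\varphi(y)$ near $0$.
\end{lem}

\begin{proof}
Compare the coefficients of the monomial $\partial_1^{N-1}u\otimes\partial_1u$ in \eqref{eq:related}. The left hand side gives $D\varphi\,B$, and $L\varphi(u)$ gives $c_ND^2\varphi$. As $F'$ has no derivative of order $N$, only its coefficient $B'$ can produce this monomial. Symmetrising, we obtain
\[
D\varphi\,\Gamma=D^2\varphi+\Gamma'[D\varphi\,\cdot,D\varphi\,\cdot].
\]
Hence $\varphi$ maps solutions of $\ddot y+\Gamma[\dot y,\dot y]=0$ to geodesics of $\Gamma'$.
\end{proof}

The transfer symbols of \cite{Fer25} are defined by $\partial_{\boldsymbol\beta}f=\widetilde\Gamma_{\boldsymbol\beta}^{\boldsymbol\gamma}\nabla_{\boldsymbol\gamma}f$, with symmetry in the upper indices. The symmetrised covariant derivatives of $f$ at $y$ are the partial derivatives of $f\circ\exp_y$ at $0$. So the symbols with one upper index are the derivatives of $\exp_y^{-1}$ at $y$, and using them amounts to computing in the normal chart centred at the current point. We do the same with counterterms.

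\begin{defn}[Transfer]
For $C\in\cC$, an equation $E$, and a germ $u$ with $u(x)=y$, set
\[
(\cT C)(E)(u)(x)\coloneq\big[(\exp_y)_\sharp\,C(\exp_y^*E)\big](u)(x).
\]
\end{defn}

\begin{expl}[The It\^o--Stratonovich correction]
Let $C=D\sigma_i\,\sigma_i$, which is in general neither geometric nor It\^o. The Christoffel symbols vanish at the centre of a normal chart, so
\[
\cT C=\nabla_{\sigma_i}\sigma_i,\qquad C-\cT C=-\Gamma[\sigma_i,\sigma_i].
\]
The first counterterm is geometric. The second is It\^o, and is (up to a constant factor) the correction of Meyer and \'Emery. Such a splitting is possible because $C(F,\sigma)-C(F,\bar\sigma)$ transforms as a vector when $\sigma\sim\bar\sigma$.
\end{expl}

The next theorem shows that the same mechanism works in every degree.

\begin{thm}[Transfer principle for counterterms]\label{thm:transfer}
The map $\cT$ is a projection of $\cC$ onto $\cC_\geo$ which preserves degrees. Moreover, the following hold for $C\in\cC$.
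\begin{enumerate}
\item If $C(\varphi_*E)=\varphi_\sharp C(E)$ for all $n$, all equations $E$ on $\R^n$ and all diffeomorphisms $\varphi$ of $\R^n$, then $C=\cT C$. In particular $C$ is geometric.
\item If, for all such $\varphi$ and all $F$ and $\sigma\sim\bar\sigma$ on $\R^n$,
\begin{equation}\label{eq:mixed}
C(\varphi_*(F,\sigma))-C(\varphi_*(F,\bar\sigma))=\varphi_\sharp\big(C(F,\sigma)-C(F,\bar\sigma)\big),
\end{equation}
then $C-\cT C$ is It\^o.
\end{enumerate}
\end{thm}

\begin{proof}
We first check locality. Differentiating the geodesic equation shows that the Taylor coefficients of $\exp_y$ at $0$ are polynomials in the jet of $\Gamma$ at $y$. Since $D\exp_y(0)=\id$, the same is true of its inverse. These polynomials have dimension zero. The jet at $0$ of the part of $\exp_y^*F$ of weight $w$ is therefore a polynomial of dimension $N-w$ in the jet of $F$ at $y$. Likewise, the variables $G_{a,b}$ of $\exp_y^*\sigma$ are linear in those of $\sigma$, with coefficients of dimension zero. The final map $(\exp_y)_\sharp$ preserves weights and again has coefficients of dimension zero. So $\cT C$ satisfies locality, and degrees are preserved.

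Now let a smooth map $\varphi$ relate $E$ to $E'$. By Lemma \ref{lem:connection}, the \emph{linear} map $D\varphi(y)$ relates $\exp_y^*E$ to $(\exp'_{\varphi(y)})^*E'$ near $0$. Affine naturality gives \eqref{eq:natural} for $C$ and this linear map. Pushing forward by the two exponential maps and evaluating at germs through $y$ gives \eqref{eq:natural} for $\cT C$ and $\varphi$. Hence $\cT C\in\cC_\geo$.

For the two remaining claims we may work on $\R^n$, by locality and a cut-off (the same one for $\sigma$ and $\bar\sigma$). Fix $F$ and $y$, and let $\chi$ be a cut-off function equal to $1$ near $0$. For small $s$, the map
\[
\psi(v)\coloneq y+v+\chi(v/s)\big(\exp_y(v)-y-v\big)
\]
has differential uniformly close to the identity. It is thus a diffeomorphism of $\R^n$, equal to $\exp_y$ near $0$. In case 1 we have $C(E)=\psi_\sharp C(\psi^*E)$, which at $y$ reads $C(E)=\cT C(E)$. This also shows that $\cT$ is the identity on $\cC_\geo$. In case 2, the same map $\psi$ serves for both $\sigma$ and $\bar\sigma$, because $\Gamma$ depends only on $F$. So \eqref{eq:mixed} gives
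\[
C(F,\sigma)-C(F,\bar\sigma)=\cT C(F,\sigma)-\cT C(F,\bar\sigma)
\]
at $y$, as required.
\end{proof}

\begin{rem}\label{rem:both}
By item 2, $\cT$ preserves $\cC_\Ito$, so that $\cC_\geo\cap\cC_\Ito=\cT(\cC_\Ito)$. This space is never trivial. It contains $\operatorname{Riem}(\partial_1u,\sigma_i)\sigma_i$, where $\operatorname{Riem}$ is the curvature of $\Gamma$.
\end{rem}

\section{Two regularisations and their common limit}\label{sec:approx}

As in \cite{BGHZ22}, we can mollify either before or after multiplying by $\sigma(u)$. For smooth $u_0$, let $S^\geo_\eps(E;u_0)$ and $S^\Ito_\eps(E;u_0)$ be the maximal solutions of
\begin{align}
\partial_tu&=Lu+F(u)+\sigma_i(u)\xi_i^\eps,\label{eq:geoapprox}\\
\partial_tu&=Lu+F(u)+\rho_\eps*\big(\sigma_i(u)\one\xi_i\big),\label{eq:itoapprox}
\end{align}
respectively. Set $s_j\coloneq j\eps^N/2$. By the support of $\rho$, the forcing in \eqref{eq:itoapprox} up to time $s_{j+1}$ involves only the solution up to time $s_j$. The equation is therefore solved classically, one step at a time. Its solution is smooth, so the product with $\one\xi_i$ is well defined.

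\begin{lem}\label{lem:exact}
$S_\eps^\geo$ satisfies the chain rule, and $S^\Ito_\eps$ satisfies the It\^o isometry.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:related} and uniqueness. For the second, let $\mu\coloneq\sigma_i(u)\one\xi_i$, defined up to the explosion time. The path $u$ on $[0,s_{j+1}]$, including a possible explosion, is a function of $\mu$ on $[0,s_j]$, and this function depends only on $F$ and $u_0$. Conditionally on the noise up to time $s_j$, the field $\mu$ on $[s_j,s_{j+1}]$ is thus centred Gaussian with covariance $(\sigma_i\otimes\sigma_i)(u(z))\delta(z-z')$. By induction on $j$, the law of $(\mu,u)$ depends on $\sigma$ only through $\sigma_i\otimes\sigma_i$.
\end{proof}

\begin{prop}[Convergence]\label{prop:conv}
For $\star\in\{\geo,\Ito\}$ there are elements $\sfa_\eps^\star\in\cG$ such that, for all $\eps_j\to0$, $E_j\to E$ and smooth $u_0$,
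\[
S^\star_{\eps_j}(\sfa^\star_{\eps_j}E_j;u_0)\to S(E;u_0)\qquad\text{in probability}.
\]
\end{prop}

For $\star=\geo$ this is Theorem \ref{thm:box} together with Lemma \ref{lem:trees}. For $\star=\Ito$ we use $\eps$-dependent kernels, as is done in \cite{BGHZ22,CCHS22}. Write $P=K+R$ and
\[
P*\rho_\eps=P+\lambda Q_\eps,\qquad \lambda\coloneq\eps^\kappa .
\]
By \cite[Lemma 10.17]{Hai14}, the singular part $\eps^{-\kappa}(K*\rho_\eps-K)$ of $Q_\eps$ satisfies \eqref{eq:kernel} uniformly in small $\eps$. Its smooth part is uniformly bounded as well. Let $Z^{\eps,\delta}$ be the BPHZ model over $\xi^\delta$ for the two kernels $P$ and $Q_\eps$. It extends $Z^\delta$, and its norms are tight as $\eps$ and $\delta$ vary, by item 2 of Theorem \ref{thm:box}. Consider
\[
\Phi_\lambda(U)\coloneq Pu_0+\mathcal P\one\big(F(U)+\sigma_i(U)\Xi_i\big)+\lambda\,\mathcal Q_\eps\one\sigma_i(U)\Xi_i .
\]
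The fixed point problem for $\Phi_0$ is \eqref{eq:fix}. The problem for $\Phi_\lambda$ has memory and cannot be restarted from its value at a given time, so we compare the two directly on long intervals.

\begin{lem}\label{lem:perturb}
Suppose that $\Phi_0$ has a fixed point $U^0\in\cD_T^{\gamma,\eta}$. For $\lambda$ small enough, $\Phi_\lambda$ has a fixed point $U\in\cD_T^{\gamma,\eta}$ with $\|U-U^0\|\lesssim\lambda$. The threshold and the constant depend only on $T$ and on norms of $U^0$, the model, the kernels and the coefficients.
\end{lem}

\begin{proof}
Write $\|\cdot\|_t$ and $\|\cdot\|'_t$ for the norms of $\cD_t^{\gamma,\eta}$ and $\cD_t^{\gamma+c,\eta+c}$. Let $U,U'$ lie in the unit ball around $U^0$, let $\lambda\leq1$, and set $H\coloneq\Phi_\lambda(U)-\Phi_\lambda(U')$. By item 3 of Theorem \ref{thm:box},
\[
\|H\|_t\lesssim\|H\|_t'\lesssim\|U-U'\|_t\quad(t\leq T),\qquad \|H\|_{t_1}\leq\tfrac14\|U-U'\|_{t_1}
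\]
for some $t_1\in(0,1]$. We claim that, uniformly in $t\geq t_1$ and $h^N\leq t_1/4$,
\begin{equation}\label{eq:volterra}
\|H\|_{t+h^N}\lesssim\|H\|_t+h^c\|H\|'_{t+h^N}.
\end{equation}

Only points with times above $t_1/4$ are involved in this bound, so the singular weights can be ignored. Let $\mathsf\Gamma$ denote the structure maps of the model, and let $z_*$ be $z$ translated back in time by $h^N$. No degree lies in $[\gamma,\gamma+c]$. So the component of degree $\beta$ of $H(z)-\mathsf\Gamma_{zz_*}H(z_*)$ is $O(h^{\gamma+c-\beta}\|H\|'_{t+h^N})$, which gives the pointwise part of \eqref{eq:volterra}. If $|z-z'|\leq h$, the corresponding component of $H(z)-\mathsf\Gamma_{zz'}H(z')$ is $O(h^c|z-z'|^{\gamma-\beta}\|H\|'_{t+h^N})$. If $|z-z'|>h$, we write this increment as
\[
\big[H(z)-\mathsf\Gamma_{zz_*}H(z_*)\big]+\mathsf\Gamma_{zz_*}\big[H(z_*)-\mathsf\Gamma_{z_*z'_*}H(z'_*)\big]-\mathsf\Gamma_{zz'}\big[H(z')-\mathsf\Gamma_{z'z'_*}H(z'_*)\big].
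\]
The middle term is controlled by $\|H\|_t$, and the other two by $h^c\|H\|'_{t+h^N}$. This proves \eqref{eq:volterra}.

Taking $h$ small, we obtain times $t_1<\cdots<t_J=T$ and a constant $A\geq1$ with
\[
\|H\|_{t_{j+1}}\leq A\|U-U'\|_{t_j}+\tfrac14\|U-U'\|_{t_{j+1}}.
\]
So $\Phi_\lambda$ is $\frac12$-Lipschitz on the unit ball around $U^0$ for the equivalent norm $\max_j(4A)^{-j}\|\cdot\|_{t_j}$. Since $\|\Phi_\lambda(U^0)-U^0\|_T\lesssim\lambda$, the contraction principle applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv} for $\star=\Ito$]
There are three steps. We identify the renormalised equation for $\delta<\eps/2$, let $\delta\to0$, and then let $\eps\to0$.

\emph{Step 1.} A fixed point of $\Phi_\lambda$ can be written $U=V+\lambda W$, where $V=\Phi_0(U)$ and $W=\mathcal Q_\eps\one\sigma_i(U)\Xi_i$. Apply item 4 of Theorem \ref{thm:box} to the system for $(V,W)$. Its right hand sides depend only on $V+\lambda W$, and that of $W$ has no drift. So an edge of type $Q_\eps$ contributes a factor $\lambda$ to $\Upsilon[\tau]$ if it leads up to a noise vertex, and a factor $0$ otherwise. The recursion \eqref{eq:bphz} is linear in the kernel on each edge, so we can sum over the types of the edges. The reconstruction $u$ of $U$ then satisfies
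\[
u=Pu_0+P*\one(F+C_{\rm dr})(u)+P*\rho_\eps*\one\big(\sigma_i(u)\xi_i^\delta+C_{\rm no}(u)\big).
\]
Here $C_{\rm dr}$ and $C_{\rm no}$ are the parts of \eqref{eq:counter} in which the root is a drift vertex and a noise vertex, respectively. The constants are those of \eqref{eq:bphz}, computed with $K*\rho_\eps$ on the edges leading up to noise vertices and with $K$ on the others.

Extracted subtrees contain the noises of their vertices. So in every tree arising in the recursion, each noise vertex other than the root is still attached to its parent by a derivative of $K*\rho_\eps$. This kernel is smooth, and is supported at times at least $\eps^N/2$. By induction from the leaves, the canonical lift of each branch above the root has two properties. Its value at time $t$ depends only on $\xi$ before time $t-\eps^N/2$. As $\delta\to0$, it converges locally uniformly together with all derivatives, in every $L^p(\Omega)$.

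On the other hand, $\xi^\delta(0)$ is centred and depends only on $\xi$ after time $-\delta^N>-\eps^N/2$. Hence $\mathbb E[\boldsymbol\Pi\tau(0)]$ vanishes if the root of $\tau$ is a noise vertex, and converges as $\delta\to0$ otherwise.

Now let the root of $\tau$ be a noise vertex. In each term of \eqref{eq:bphz}, either $\tau/A$ has a noise vertex at its root, or a component of $A$ does. By induction, $\ell(\tau)=0$. It follows in the same way that all constants converge. Thus $C_{\rm no}=0$. By Lemma \ref{lem:trees}, $C_{\rm dr}$ is a counterterm, and it converges to some $C_\eps\in\cC$. We set $\sfa_\eps^\Ito\coloneq\id+C_\eps$.

\emph{Step 2.} By uniqueness, $u$ is the classical solution $u^{\eps,\delta}$ of \eqref{eq:itoapprox} with drift $F+C_{\rm dr}$ and noise $\xi^\delta$. As $\delta\to0$, the drifts converge, and $\one\xi^\delta\to\one\xi$ in probability as distributions. Smooth convergence of the solutions on $[0,s_j]$ then gives smooth convergence of the forcing on $[0,s_{j+1}]$, and hence of the solutions there, before explosion. So $u^{\eps,\delta}\to S_\eps^\Ito(\sfa_\eps^\Ito E;u_0)$ in probability.

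\emph{Step 3.} Given $\eps_j$ and $E_j$, let $u_j$ be the solution $u^{\eps_j,\delta_j}$ for the equation $E_j$. By Step 2, we can choose $\delta_j<\eps_j/2$ so small that the distance from $u_j$ to $S^\Ito_{\eps_j}(\sfa^\Ito_{\eps_j}E_j;u_0)$ tends to $0$ in probability. Fix $T$, and work on the event that $S(E;u_0)$ exists beyond time $T$. With probability tending to $1$, the solution $U^0_j$ of \eqref{eq:fix} for $Z^{\delta_j}$ and $E_j$ exists on $(0,T]$. These solutions have tight norms, and their reconstructions converge to $S(E;u_0)$. The norms of $Z^{\eps_j,\delta_j}$ are also tight, and $\lambda=\eps_j^\kappa\to0$. Lemma \ref{lem:perturb} therefore shows that $u_j\to S(E;u_0)$ on $[0,T]$ in probability. Since $T$ was arbitrary, the proof is complete.
\end{proof}

\section{Solution theories with both symmetries}\label{sec:both}

We say that a solution theory \emph{has the symmetry} $\geo$ if it satisfies the chain rule, and the symmetry $\Ito$ if it satisfies the It\^o isometry. Equality in law for all smooth initial conditions is written $\approx$.

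To pass from laws to counterterms we need a form of injectivity. Call a family of maps $(\Lambda_\theta)_{\theta>0}$ on the drifts of $\R^n$ \emph{triangular} if
\[
\Lambda_\theta F=F+\sum_{l\geq1}\theta^l\Lambda^{(l)}(F),
\]
where the sum is finite, and the part of $\Lambda^{(l)}(F)$ of weight $w$ is a differential polynomial, with smooth coefficients, in the parts of $F$ of weight greater than $w$. For fixed $\sigma$ and $\sfc\in\cG$, the family $\sfc_{\sqrt\theta\sigma}$ is triangular. Triangular families are stable under composition, and under conjugation by $\varphi_*$ for a diffeomorphism $\varphi$.

\begin{lem}[Rigidity]\label{lem:rigid}
Let $S'$ be a solution theory, fix $\sigma$, and let $\Lambda$ be triangular. If
\[
S'(\Lambda_\theta F,\sqrt\theta\sigma)\approx S'(F,\sqrt\theta\sigma)\qquad\text{for all }F\text{ and }\theta,
\]
then $\Lambda_\theta=\id$ for all $\theta$.
\end{lem}

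\begin{proof}
The idea is to iterate $\Lambda_\theta$ until its effect survives as the noise vanishes. Suppose the claim fails. Let $l$ be minimal with $\Lambda^{(l)}\neq0$, and let $w$ be the largest weight in which $\Lambda^{(l)}$ is not identically zero. Choose $F$ such that the part $\Lambda^{(l)}(F)_w$ of weight $w$ is non-zero.

Consider the iterates $\Lambda_\theta^jF$ for $\theta\leq1$ and $j\leq j_\theta\coloneq\lfloor\theta^{-l}\rfloor$. By downward induction on the weight, they form a bounded, hence relatively compact, set of drifts. The parts of weight above $w$ change by $O(\theta^{l+1})$ at each step, so by $O(\theta)$ in total. Therefore the part of weight $w$ of $\Lambda_\theta^{j_\theta}F$ converges to $F_w+\Lambda^{(l)}(F)_w$. Along a sequence $\theta\to0$ we thus have $\Lambda_\theta^{j_\theta}F\to F_\infty\neq F$.

The hypothesis gives $S'(\Lambda_\theta^{j_\theta}F,\sqrt\theta\sigma)\approx S'(F,\sqrt\theta\sigma)$. By continuity, $F_\infty$ and $F$ have the same deterministic solutions, which is a contradiction.
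\end{proof}

\begin{cor}\label{cor:torsor}
Let $S'$ be a solution theory and $\sfc\in\cG$. If $S'\circ\sfc\approx S'$, then $\sfc=\id$. If $S'$ has the symmetry $\star$, then $S'\circ\sfc$ has it if and only if $\sfc\in\cG_\star$.
\end{cor}

\begin{proof}
The first claim is immediate from Lemma \ref{lem:rigid}, and the ``if'' part of the second is immediate from the definitions. Suppose that $S'$ and $S'\circ\sfc$ both satisfy the chain rule, and let $\varphi$ be a diffeomorphism. Then
\[
S'(\sfc_\sigma F,\sigma)=S'(\varphi^*\sfc_{\varphi_*\sigma}\varphi_*F,\sigma).
\]
This also holds with $\sqrt\theta\sigma$ in place of $\sigma$, so Lemma \ref{lem:rigid} gives $\varphi^*\sfc_{\varphi_*\sigma}\varphi_*\sfc_\sigma^{-1}=\id$. By item 1 of Theorem \ref{thm:transfer}, $\sfc\in\cG_\geo$. If instead both satisfy the It\^o isometry and $\sigma\sim\bar\sigma$, then
\[
S'(\sfc_\sigma F,\sigma)\approx S'(\sfc_{\bar\sigma}F,\bar\sigma)\approx S'(\sfc_{\bar\sigma}F,\sigma).
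\]
The lemma now gives $\sfc_{\bar\sigma}\sfc_\sigma^{-1}=\id$.
\end{proof}

We first obtain the symmetries one at a time.

\begin{prop}\label{prop:one}
For each $\star\in\{\geo,\Ito\}$ there is a solution theory with the symmetry $\star$. For smooth initial conditions, every such theory is the limit in probability of $S_\eps^\star\circ\mathsf s_\eps$ for some $\mathsf s_\eps\in\cG_\star$.
\end{prop}

\begin{proof}
Choose a graded complement $\mathcal W$ of $\cC_\star$ in $\cC$. By the last statement of Lemma \ref{lem:group}, we can choose $W_\eps\in\mathcal W$, one degree at a time, so that
\[
\mathsf s_\eps\coloneq\sfa^\star_\eps\sfb_\eps\in\cG_\star,\qquad \sfb_\eps\coloneq\id+W_\eps .
\]
By Lemma \ref{lem:exact}, $S_\eps^\star\circ\mathsf s_\eps$ has the symmetry $\star$.

We claim that $W_\eps$ is bounded as $\eps\to0$. Set $|W|\coloneq\sum_l\|W^{(l)}\|^{1/l}$, and suppose that $\theta_j\coloneq|W_{\eps_j}|^{-1}\to0$ for some $\eps_j\to0$. Along a subsequence, $\sum_l\theta_j^lW_{\eps_j}^{(l)}$ converges to some $W\in\mathcal W$ with $|W|=1$. For every equation $(F,\sigma)$ we then have
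\[
\sfb_{\eps_j}(F,\sqrt{\theta_j}\sigma)\to(F+W(F,\sigma),0).
\]
By Proposition \ref{prop:conv}, $(S^\star_{\eps_j}\circ\mathsf s_{\eps_j})(F,\sqrt{\theta_j}\sigma;u_0)$ converges to the deterministic solution with drift $F+W(F,\sigma)$. The symmetry passes to this limit, and drifts are determined by their solutions. If $\star=\Ito$, it follows that $W$ is It\^o. If $\star=\geo$, it follows that $W$ commutes with diffeomorphisms, so it is geometric by Theorem \ref{thm:transfer}. Either conclusion contradicts $\mathcal W\cap\cC_\star=0$.

Let $\sfb$ be a limit point of $\sfb_\eps$. By Proposition \ref{prop:conv}, $S\circ\sfb$ is a subsequential limit of $S^\star_\eps\circ\mathsf s_\eps$, so it has the symmetry $\star$. If $\sfb'$ is another limit point, then $\sfb^{-1}\sfb'\in\cG_\star$ by Corollary \ref{cor:torsor}. Were $\sfb'\neq\sfb$, the lowest part of $\sfb^{-1}\sfb'-\id$ would be that of $\sfb'-\sfb$, and so a non-zero element of $\mathcal W\cap\cC_\star$. Hence $\sfb_\eps\to\sfb$. By the same corollary, any other theory with the symmetry $\star$ is $S\circ\sfb\sfc$ with $\sfc\in\cG_\star$, and this is the limit of $S_\eps^\star\circ\mathsf s_\eps\sfc$.
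\end{proof}

The transfer principle now allows us to move from one symmetric theory towards the other without losing either symmetry.

\begin{thm}[Chain rule and It\^o isometry]\label{thm:main}
Let $N$ be even and $1\leq d<N$.
\begin{enumerate}
\item There is a solution theory $S^\natural$ for \eqref{eq:spde} which satisfies both the chain rule and the It\^o isometry.
\item The solution theories with both properties are exactly the $S^\natural\circ\sfc$ with $\sfc\in\id+\cT(\cC_\Ito)$. Distinct elements $\sfc$ give theories with distinct laws.
\item For smooth initial conditions, each of these theories is the limit in probability of \eqref{eq:geoapprox} renormalised by geometric counterterms, and also of \eqref{eq:itoapprox} renormalised by It\^o counterterms.
\end{enumerate}
\end{thm}

\begin{proof}
Items 2 and 3 follow from item 1, Corollary \ref{cor:torsor}, Remark \ref{rem:both} and Proposition \ref{prop:one}. For item 1, we prove the following statement by induction on $l\geq1$: there are a solution theory $S'$ satisfying the chain rule, and an element $\sfc\in\cG$ with no parts of degree below $l$, such that $S'\circ\sfc$ satisfies the It\^o isometry. The case $l=1$ is Proposition \ref{prop:one}. For $l>N/(N-d)$ we have $\sfc=\id$, which is the theorem.

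Assume the statement for $l$, and let $C$ be the part of $\sfc$ of degree $l$. Let $\sigma\sim\bar\sigma$, let $\varphi$ be a diffeomorphism of $\R^n$, and set $\sigma'\coloneq\varphi_*\sigma$ and $\bar\sigma'\coloneq\varphi_*\bar\sigma$. Then $\sigma'\sim\bar\sigma'$. With $F_1\coloneq\sfc_\sigma\sfc_{\bar\sigma}^{-1}F$, we have
\begin{align}
S'(F,\bar\sigma;u_0)&\approx S'(F_1,\sigma;u_0)\label{eq:m1}\\
&=\varphi^{-1}\big(S'(\varphi_*F_1,\sigma';\varphi(u_0))\big)\label{eq:m2}\\
&\approx\varphi^{-1}\big(S'(\sfc_{\bar\sigma'}\sfc_{\sigma'}^{-1}\varphi_*F_1,\bar\sigma';\varphi(u_0))\big)\label{eq:m3}\\
&=S'(\varphi^*\sfc_{\bar\sigma'}\sfc_{\sigma'}^{-1}\varphi_*F_1,\bar\sigma;u_0).\label{eq:m4}
\end{align}
\begin{description}
\item[\eqref{eq:m1}] is the It\^o isometry of $S'\circ\sfc$, for the drift $\sfc_{\bar\sigma}^{-1}F$.
\item[\eqref{eq:m2}, \eqref{eq:m4}] are the chain rule of $S'$. It applies to both $\varphi$ and $\varphi^{-1}$, so the explosion times agree.
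\item[\eqref{eq:m3}] is the It\^o isometry of $S'\circ\sfc$ in the new coordinates.
\end{description}
The same identities hold with $\sigma$ and $\bar\sigma$ multiplied by $\sqrt\theta$. Thus
\[
\varphi^*\sfc_{\bar\sigma'}\sfc_{\sigma'}^{-1}\varphi_*\sfc_\sigma\sfc_{\bar\sigma}^{-1}
\]
defines a triangular family to which Lemma \ref{lem:rigid} applies, and it must be the identity. Its coefficient of $\theta^l$ is
\[
(\varphi^{-1})_\sharp\big(C(\varphi_*F,\bar\sigma')-C(\varphi_*F,\sigma')\big)-\big(C(F,\bar\sigma)-C(F,\sigma)\big),
\]
and the vanishing of this expression is \eqref{eq:mixed}. By Theorem \ref{thm:transfer},
\[
\sfp\coloneq\id+\cT C\in\cG_\geo,\qquad \sfq\coloneq\id+(C-\cT C)\in\cG_\Ito .
\]
So $S'\circ\sfp$ satisfies the chain rule, and
\[
(S'\circ\sfp)\circ(\sfp^{-1}\sfc\,\sfq^{-1})=(S'\circ\sfc)\circ\sfq^{-1}
\]
satisfies the It\^o isometry. By Lemma \ref{lem:group}, $\sfp^{-1}\sfc\,\sfq^{-1}$ has no parts of degree below $l$, and its part of degree $l$ is $-\cT C+C-(C-\cT C)=0$. This completes the induction.
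\end{proof}

\section{Stochastic PDEs with values in manifolds}\label{sec:mfd}

Let $M$ be a closed manifold. An \emph{equation on $M$} consists of an equation in each chart, such that the transition maps relate these to one another. A smooth map between manifolds relates two equations if it does so in charts. The group $\cG_\geo$ acts on equations on $M$.

Given an embedding $\iota\colon M\to\R^n$, an \emph{extension} of $E$ is an equation $\widetilde E$ on $\R^n$ such that $\iota$ relates $E$ to $\widetilde E$. Extensions always exist. To see this, let $\pi$ be a smooth retraction of a tubular neighbourhood onto $\iota(M)$, and let $\chi$ be a cut-off supported in this neighbourhood and equal to $1$ on $\iota(M)$. For a map $v=\iota(y)$ into $\iota(M)$, the expression
\[
H(v)\coloneq D\iota(y)\big(Ly+F(y)\big)-Lv
\]
is independent of the chart and contains no derivative of order $N$. We may then take
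\begin{equation}\label{eq:ext}
\widetilde F(u)\coloneq\chi(u)H(\pi(u)),\qquad\widetilde\sigma_i\coloneq\chi\cdot(\iota_*\sigma_i)\circ\pi .
\end{equation}

\begin{thm}[Intrinsic solutions on manifolds]\label{thm:mfd}
Fix a solution theory $S^\natural$ as in Theorem \ref{thm:main}. Let $E$ be an equation on $M$, and let $u_0\in C^\eta$ be $M$-valued. Then $S^\natural(\widetilde E;\iota(u_0))$ takes values in $\iota(M)$. The resulting $M$-valued path does not depend on the embedding or on the extension. It satisfies the chain rule for all smooth maps between closed manifolds, and its law depends on $\sigma$ only through $\sigma_i\otimes\sigma_i$.
\end{thm}

\begin{proof}
By continuity we may assume that $u_0$ is smooth. We have $S^\natural=\lim S_\eps^\geo\circ\mathsf s_\eps$ with $\mathsf s_\eps$ geometric, so $\mathsf s_\eps\widetilde E$ is an extension of $\mathsf s_\eps E$. For the first claim it is therefore enough to show that, for any extension, a solution $u$ of \eqref{eq:geoapprox} starting in $\iota(M)$ stays there.

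Let $\psi\coloneq\id-\pi$ and $w\coloneq\psi(u)$. While $u$ is in the tubular neighbourhood,
\[
\partial_tw-Lw=D\psi(u)\big(Lu+\widetilde F(u)+\widetilde\sigma_i(u)\xi_i^\eps\big)-L\psi(u).
\]
The derivatives of order $N$ cancel on the right hand side. That side also vanishes if $u$ is replaced by $\pi(u)=u-w$, because the extension is tangent to $\iota(M)$. It is thus $O(\|w\|_{C^{N-1}})$, locally in time. Duhamel's formula gives
\[
\|w(t)\|_{C^{N-1}}\lesssim\int_0^t(t-s)^{-(N-1)/N}\|w(s)\|_{C^{N-1}}\,\mathrm ds,
\]
so $w=0$.

Now let $\varphi\colon M\to M'$ relate $E$ to $E'$, and choose arbitrary embeddings $\iota,\iota'$ and extensions $\widetilde E,\widetilde E'$. Their product, driven by the same noises, is an extension of $E$ for the embedding $(\iota,\iota'\circ\varphi)$. By the first claim, its solution stays in the image of this embedding. The two projections relate the product to $\widetilde E$ and $\widetilde E'$. By the chain rule of $S^\natural$, the components of the solution are therefore the solutions of $\widetilde E$ and $\widetilde E'$. The second component is a smooth function of the first, so the product explodes exactly when the first component does. This proves the chain rule for $\varphi$. Taking $\varphi=\id$ gives independence of all choices.

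Finally, if $\sigma\sim\bar\sigma$ on $M$, then their extensions \eqref{eq:ext} are equivalent on $\R^n$, and the It\^o isometry of $S^\natural$ applies.
\end{proof}

Let $h$ be a Riemannian metric on $M$, and let $N=2k$. The polyharmonic energy of $u\colon\T^d\to M$ is
\[
\mathcal E_k(u)\coloneq\frac12\int_{\T^d}|\nabla^{k-1}\mathrm du|_h^2 .
\]
In a chart, each component of $\nabla^{k-1}\mathrm du$ is a derivative of $u$ of order $k$, plus terms of weight $k$ containing only lower derivatives. The negative $L^2$ gradient of $\mathcal E_k$ is therefore of the form $Lu+F(u)$, with $F$ a drift. As the gradient is intrinsic, these drifts are related by the transition maps. Vector fields with $\sigma_i\otimes\sigma_i=h^{-1}$ can be built from local orthonormal frames and a partition of unity, but there is no canonical choice.

\begin{cor}[Stochastic polyharmonic map heat flow]
Let $k\geq1$ and $d<2k$, and fix $S^\natural$. For every closed Riemannian manifold $(M,h)$, the equation
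\[
\partial_tu=-\operatorname{grad}\mathcal E_k(u)+\sqrt2\,\sigma_i(u)\xi_i,\qquad\sigma_i\otimes\sigma_i=h^{-1},
\]
defines an $M$-valued process up to an explosion time. Its law depends only on $(M,h)$ and on the initial condition, and is equivariant under isometries.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:mfd}. An isometry $\varphi$ relates $(F,\sigma)$ to $(F,\varphi_*\sigma)$, and $\varphi_*\sigma\sim\sigma$.
\end{proof}

For $k=1$ this is the setting of \cite{BGHZ22}. For $k=2$ it gives the stochastic biharmonic map heat flow on $\T^1$, $\T^2$ and $\T^3$. In the last case the divergent trees have up to eight noises.

\section{Conclusions and further directions}\label{sec:concl}

The chain rule and the It\^o isometry are compatible for every equation \eqref{eq:spde} with $d<N$. The reason is the one already seen for stochastic differential equations on a manifold with a connection: the normal charts make any correction covariant, and they do not depend on the noise coefficients.

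Our solutions exist up to an explosion time, and we make no claim about global existence. For $N\geq4$ there is no maximum principle, so this is likely to depend on the geometry of the target.

Theorem \ref{thm:main} leaves a finite-dimensional choice, parametrised by $\cT(\cC_\Ito)$. For the polyharmonic flows, one would like to know whether some choice makes the dynamics reversible for a rigorous version of the formal measure $e^{-\mathcal E_k(u)}\,\mathrm du$, and if so which.

Finally, we have used that the principal part is scalar with constant coefficients. Geometric evolutions such as the elastic and Willmore flows are quasilinear and have an additional invariance under reparametrisation of the domain. Treating them would require a transfer principle that acts on the domain and the target together.

\end{document}
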